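\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm, mathtools}
\usepackage[left=2.5cm,right=2.5cm,top=2cm,bottom=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sys}{sys}

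\begin{document}

\title{Hyperbolic groups without \\ subgroups of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n \geq 3$ we construct a torsion-free hyperbolic group of dimension $n$, with property $(T)$, all of whose infinite-index subgroups have homological dimension at most $\lceil n/2 \rceil$. In particular, for every $k$ there is a hyperbolic group with no infinite-index quasiconvex subgroup of codimension at most $k$. This answers a question of Gromov in all dimensions $n \geq 2k+2$. The examples are random quotients of real hyperbolic lattices, at density slightly below $1/2$.
\end{abstract}

\section{Introduction}

A group of dimension $n$ usually has subgroups of every smaller dimension, and it is a difficult problem to decide how badly this can fail for hyperbolic groups. In Bestvina's problem list, Gromov asks whether there is a hyperbolic group of a given dimension $n$ in which every infinite-index subgroup is free, or one that has no (quasiconvex) subgroups of codimension at most $k$, for a given $k \leq n-2$ \cite[Question 1.7]{bestvina}. Here subgroups of finite index are of course excluded.

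To our knowledge, the best examples for the second question are due to Connell--Farb--McReynolds \cite{CFM}: torsion-free cocompact lattices in $\mathrm{Sp}(m,1)$ with $m \geq 2$ work for $k = 1$, and those in $F_4^{-20}$ work for $k \leq 3$. Larger gaps are known outside of the hyperbolic world. Connell--McReynolds--Wang found a gap proportional to the rank for Zariski dense discrete subgroups of simple Lie groups \cite{CMW:higher}. Fournier-Facio--Sun built finitely generated groups with arbitrary gaps \cite{FFS}; these are not finitely presented, and the authors ask what happens for hyperbolic groups.

We show that in a hyperbolic group the gap can be arbitrarily large, and can in fact take up half of all dimensions. We write $\hd$ and $\cd$ for homological and cohomological dimension over $\Z$.

\begin{thmA}
\label{main}
For every $n \geq 3$ there exists a group $G_n$ with the following properties.
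\begin{enumerate}
    \item $G_n$ is torsion-free hyperbolic, and has property $(T)$.
    \item $G_n$ has a finite $n$-dimensional classifying space, and $H_n(G_n; \Z) \cong \Z$. In particular $\hd(G_n) = \cd(G_n) = n$.
    \item Every subgroup $H < G_n$ of infinite index satisfies $\hd(H) \leq \lceil n/2 \rceil$.
\end{enumerate}
\end{thmA}

The subgroup $H$ is not assumed to be finitely generated. For countable groups $\cd \leq \hd + 1$, and the two dimensions agree for groups of type $FP_\infty$ \cite[Theorem 4.6]{bieri}, such as quasiconvex subgroups of $G_n$. So Gromov's second question has a positive answer for every $k$, as soon as $n \geq 2k+2$.

\begin{corA}
\label{gromov}
Let $k \geq 1$ and $n \geq 2k+2$. There exists a torsion-free hyperbolic group of cohomological dimension $n$ with no infinite-index quasiconvex subgroup of cohomological dimension at least $n-k$. \qed
\end{corA}

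Our method says nothing in the range $n < 2k+2$, and in particular it leaves Gromov's first question open: see Remark \ref{limits}.

Following \cite{FFS}, the \emph{dimension spectrum} of a group is the set of homological dimensions of its subgroups. Theorem \ref{main} implies that the upper half of the spectrum of a hyperbolic group can be prescribed freely.

\begin{corA}
\label{spectra}
Let $m \geq 2$ and $\{0, \ldots, m\} \subseteq S \subseteq \{0, \ldots, 2m\}$. Then $S$ is the dimension spectrum of a torsion-free hyperbolic group.
\end{corA}

\begin{proof}
Take the free product of a closed hyperbolic surface group with the groups $G_n$, for $n \in S$, $n \geq 3$. Every element of $S$ occurs in the spectrum. A subgroup of $G_n$ has dimension $n$ if it has finite index, and at most $m$ otherwise. By the Kurosh subgroup theorem, no further values occur.
\end{proof}

For example, $\{0,1,2,4\}$ is such a spectrum. The gap also has consequences for actions on complexes, with no curvature assumption.

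\begin{corA}
\label{orbits}
Every cellular action of $G_n$ on an acyclic CW-complex of dimension less than $\lfloor n/2 \rfloor$ has a finite orbit of cells.
\end{corA}

\begin{proof}
Otherwise all cell stabilisers have homological dimension at most $\lceil n/2 \rceil$. The equivariant homology spectral sequence \cite[VII.7]{brown} then gives $H_n(G_n; \Z) = 0$.
\end{proof}

The examples in \cite{CFM} rest on two facts: Corlette's gap for critical exponents \cite{corlette}, and an inequality that bounds homological dimension in terms of the critical exponent. The second fact is strongest in real hyperbolic space, where it is due to Kapovich \cite{kapovich}, but there the first one fails. Our strategy is to create the missing gap by passing to a quotient, in a way that does not affect homology in degrees at least $3$.

\begin{thmA}
\label{main quotient}
Let $M$ be a closed orientable hyperbolic manifold of dimension $n \geq 3$, and let $\varepsilon > 0$. One can attach finitely many $2$-cells to $M$ to obtain a complex $X$ with the following properties.
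\begin{enumerate}
    \item $X$ is aspherical.
    \item $\pi_1(X)$ is hyperbolic and has property $(T)$.
    \item Every infinite-index subgroup of $\pi_1(M)$ that contains the kernel of $\pi_1(M) \to \pi_1(X)$ has critical exponent at most $\frac{n-1}{2} + \varepsilon$.
\end{enumerate}
\end{thmA}

Quotients that preserve homology in high degrees are familiar from group-theoretic Dehn filling \cite{PS, FFS}, and property $(T)$ is known to force some gap in the growth of subgroups \cite{CDS}. However, we need a gap that is linear in $n$, and for this we use random relators at density close to $1/2$ \cite{gromov:asymptotic}. For closely related models of random quotients, hyperbolicity below density $1/2$ is a theorem of Ollivier \cite{ollivier}, and property $(T)$ above density $1/3$ is a theorem of Ashcroft \cite{ashcroft}, which extends work of \.{Z}uk and Kotowski--Kotowski \cite{zuk, KK}. We need more on both sides, namely asphericity in all degrees and a sharp bound on growth, so we give complete proofs in a model that is convenient for us.

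\section{Homology and critical exponents}
\label{s:prelim}

We begin with the observation that lets us compute the dimension of subgroups of the quotient inside the original group.

\begin{proposition}
\label{transfer}
Let $M$ be an aspherical complex, and let $X$ be an aspherical complex obtained from $M$ by attaching $2$-cells. Let $H < \pi_1(X)$, and let $L < \pi_1(M)$ be its preimage. Then $\hd(H) \leq \max\{2, \hd(L)\}$.
\end{proposition}

\begin{proof}
Write $\Lambda = \pi_1(M)$ and $G = \pi_1(X)$, and let $V$ be a $\Z H$-module. As a $\Lambda$-module, $V' \coloneqq \mathrm{Ind}_H^G V$ is isomorphic to $\mathrm{Ind}_L^\Lambda V$. The relative homology $H_j(X, M; V')$ vanishes for $j \neq 2$. So for $j \geq 3$ Shapiro's lemma gives
\[H_j(H; V) \cong H_j(G; V') \cong H_j(\Lambda; V') \cong H_j(L; V). \qedhere\]
\end{proof}

For the rest of the paper we fix a closed orientable hyperbolic manifold $M = \Lambda \backslash \HH^n$ with $n \geq 3$, and a point $o \in \HH^n$. We set $h \coloneqq n-1$ and $|g| \coloneqq \dist(o, go)$, and we let $\gamma_g \colon [0, |g|] \to \HH^n$ be the geodesic from $o$ to $go$. Its projection to $M$ is the \emph{geodesic loop} of $g$. We denote by $\Delta$ the diameter of $M$, and by $\sys > 0$ the least translation length of a non-trivial element of $\Lambda$. Comparing volumes, there is a constant $C$ such that for all $x, y \in \HH^n$ and $r \geq 0$:
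\begin{equation}
\label{eq:count}
\#\{g \in \Lambda : \dist(x, gy) \leq r\} \leq Ce^{hr} \quad \text{and} \quad \#\{g \in \Lambda : |g| \leq r\} \geq C^{-1}e^{hr}.
\end{equation}
The \emph{critical exponent} of a subgroup $L < \Lambda$ is
\[\delta(L) \coloneqq \limsup_{r \to \infty} \frac{1}{r} \log \#\{g \in L : |g| \leq r\}.\]
Since $\Lambda$ is torsion-free and has no parabolic elements, Kapovich's inequality takes the following form.

\begin{theorem}[{\cite[Theorem 1.1]{kapovich}, see also \cite{CMW:flow}}]
\label{kapovich}
Every subgroup $L < \Lambda$ satisfies $\hd(L) \leq \delta(L) + 1$.
\end{theorem}

We will also use that groups with few generators and large displacement are free. This principle goes back to Gromov \cite{gromov:hyp}. The version below follows by applying the cited theorem to a generating tuple of minimal size.

\begin{theorem}[{\cite[Theorem 2.4]{KW}}]
\label{free}
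For every $k$ there exists $\ell_k$ such that the following holds. If $F < \Lambda$ is generated by $k$ elements, and every non-trivial element of $F$ moves every point of $\HH^n$ by at least $\ell_k$, then $F$ is free.
\end{theorem}

\section{Random quotients}
\label{s:random}

In this section we describe the model and prove an isoperimetric inequality for it.

\subsection{The model}

For a large real number $R$, let $B \coloneqq \{g \in \Lambda : |g| \leq R\}$ and $b \coloneqq |B|$. The set $B$ is symmetric and contains the identity, and $\log b = hR + O(1)$ by \eqref{eq:count}. Subdividing $\gamma_g$, and moving the subdivision points to the orbit of $o$, we see that
\begin{equation}
\label{eq:generate}
\text{if } |g| \leq k(R - 2\Delta), \text{ then } g \text{ is a product of } k \text{ elements of } B.
\end{equation}

\begin{definition}
Fix a \emph{density} $0 < d < 1/2$ and set $q \coloneqq \lfloor b^{6d} \rfloor$. Choose elements $a_{ij} \in B$ independently and uniformly, for $1 \leq i \leq q$ and $1 \leq j \leq 6$, and let
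\[r_i \coloneqq a_{i1} a_{i2} \cdots a_{i6}.\]
Let $K$ be the normal closure of the $r_i$ in $\Lambda$, and let $G \coloneqq \Lambda/K$. Let $c_i$ be the concatenation of the geodesic loops of $a_{i1}, \ldots, a_{i6}$, and let $X$ be obtained from $M$ by attaching a $2$-cell along each $c_i$. Thus $\pi_1(X) = G$.
\end{definition}

The image of $g \in \Lambda$ in $G$ is denoted by $\bar g$. A statement holds \emph{with high probability} if its probability tends to $1$ as $R \to \infty$, with $M$ and $d$ fixed. We always assume that $R$ is large enough, and $C$ stands for constants that are independent of $R$ and may change from line to line.

\subsection{Matches}

The first step is to show that a bounded number of relators cannot overlap too much. For a tuple $a = (a_1, \ldots, a_p) \in B^p$, let $T(a)$ be the disjoint union of the intervals $[0, |a_j|]$. We equip it with the lexicographic order and with Lebesgue measure. The geodesics $\gamma_{a_j}$ combine to a map $\gamma \colon T(a) \to \HH^n$. Set $\theta \coloneqq R^{-1/2}$.

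\begin{definition}
A \emph{match} in $a$ consists of an isometry $\tau \colon I \to I'$ between connected closed intervals of $T(a)$, and an element $\lambda \in \Lambda$, such that:
\begin{enumerate}
    \item $\dist(\gamma(t), \lambda \gamma(\tau t)) \leq \theta$ for all $t \in I$;
    \item if $I$ and $I'$ lie in the same component of $T(a)$, then $\lambda \neq 1$;
    \item $\tau t < t$ for all $t \in I$.
\end{enumerate}
Given a family of matches, a point of $T(a)$ is \emph{repeated} if it lies in the domain of one of them, and \emph{new} otherwise.
\end{definition}

If $I$ and $I'$ lie in the same component, then the first two conditions give
\begin{equation}
\label{eq:shift}
|t - \tau t| \geq \sys - \theta \geq \sys/2 \quad \text{for all } t \in I.
\end{equation}
So whenever $(\tau, \lambda)$ satisfies the first two conditions, one of $(\tau, \lambda)$ and $(\tau^{-1}, \lambda^{-1})$ is a match.

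\begin{lemma}
\label{counting}
For all $p, k \geq 1$ there is a constant $C$ such that the following holds for all $\ell \geq 0$. At most $e^{h\ell + C\sqrt{R}}$ tuples $a \in B^p$ admit a family of at most $k$ matches whose set of new points has measure at most $\ell$.
\end{lemma}

\begin{proof}
Cut $T(a)$ at the endpoints of the domains of the matches. This gives at most $p + 2k$ closed intervals, which we call pieces. Each piece either lies in the domain of a match, or its interior consists of new points; we call it repeated or new accordingly. For each endpoint $t$ of a piece choose $g_t \in \Lambda$ with $\dist(g_t o, \gamma(t)) \leq \Delta$. At the two ends of $[0, |a_j|]$ we choose $1$ and $a_j$, so that the $g_t$ determine $a$.

We first record the number of pieces in each component, their types, and their lengths rounded up to integers. There are at most $R^C$ possibilities. Next we reveal the $g_t$ in increasing order. Let $[u, v]$ be a piece, and suppose that $g_t$ is known for all $t \leq u$. By convexity of the distance, the image of an earlier piece $[t, t']$ lies within $\Delta$ of the segment $[g_t o, g_{t'} o]$. So the known data determine a set $Z \subset \HH^n$ of at most $CR$ points, such that $\gamma(s)$ lies within $\Delta + 1$ of $Z$ for all $s \leq u$.

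If $[u, v]$ is new, then by \eqref{eq:count} there are at most $Ce^{h\lceil v-u \rceil}$ possibilities for $g_v$. Suppose instead that $[u,v]$ lies in the domain of a match $(\tau, \lambda)$. Since $\tau u < u$, the element $\lambda$ moves some point of $Z$ to within $2\Delta + 2$ of $g_u o$. This leaves at most $CR$ possibilities for $\lambda$. Let $m \geq 1$ be minimal such that $\tau^m v \leq u$. The iterates are defined as long as they stay in $[u, v]$, and $m \leq 2R/\sys + 1$ by \eqref{eq:shift}. Then
\[\dist(\gamma(v), \lambda^m \gamma(\tau^m v)) \leq m\theta \leq C\sqrt{R},\]
so $g_v o$ lies within $C\sqrt{R}$ of $\lambda^m Z$. Summing over $\lambda$ and $m$, there are at most $e^{C\sqrt{R}}$ possibilities for $g_v$.

The lengths of the new pieces add up to at most $\ell$, so the product of these bounds is at most $e^{h\ell + C\sqrt{R}}$.
\end{proof}

\begin{corollary}
\label{few matches}
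Fix $k \geq 1$ and $0 < \eta < 1-d$. With high probability, the following holds. Let $i_1, \ldots, i_j$ be distinct indices, in any order, with $j \leq k$. Then for every family of at most $k$ matches in the tuple $(a_{i_1 1}, \ldots, a_{i_1 6}, \ldots, a_{i_j 1}, \ldots, a_{i_j 6})$, the set of new points has measure at least $6jR(1 - d - \eta)$.
\end{corollary}

\begin{proof}
Each such tuple is uniformly distributed in $B^{6j}$. By Lemma \ref{counting}, the probability of failure is at most
\[\sum_{j=1}^k q^j \, b^{-6j} \, e^{6jhR(1-d-\eta) + C\sqrt{R}} \leq \sum_{j=1}^k Ce^{-6jhR\eta + C\sqrt{R}},\]
which tends to $0$.
\end{proof}

\subsection{Diagrams and bands}

An \emph{expression} for an element $w \in K$ is an equality
\[w = \prod_{l=1}^N g_l \, r_{i_l}^{s_l} \, g_l^{-1}\]
in $\Lambda$, where $g_l \in \Lambda$ and $s_l = \pm 1$. Its \emph{size} is $N$, and its \emph{class} is the element $\sum_l s_l \bar g_l \ee_{i_l}$ of the free module $\Z G^q$ with basis $\ee_1, \ldots, \ee_q$. It is \emph{minimal} if no expression for $w$ with the same class has smaller size.

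We will work with the topological counterpart of this notion. A \emph{diagram} for $w$ is an oriented disc with holes $\Sigma$, with a base point on each boundary component, and a map $f \colon \Sigma \to M$. The outer boundary maps to the geodesic loop of $w$. Each hole carries an index $i$ and a sign $s$, and its boundary maps to $c_i^s$. All boundary components are read anticlockwise. A path from the outer base point to the base point of a hole defines an element $g \in \Lambda$, and $\bar g$ does not depend on the path, because $f_* \pi_1(\Sigma) < K$. The class of the diagram is the sum of the terms $s \bar g \ee_i$ over all holes.

Every expression of size $N$ gives a diagram with $N$ holes and the same class. Conversely, a diagram gives an expression, by cutting along a system of disjoint arcs from the outer base point to the holes. So we can speak of minimal diagrams.

We divide the boundary of each hole into six edges, labelled by the $a_{ij}$, and we regard the outer boundary as one edge labelled by $w$. An edge with label $g \neq 1$ is parametrised by $[0, |g|]$, so that $f$ restricts to the projection of $\gamma_g$. Edges with trivial label have measure zero.

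\begin{definition}
A \emph{band} is a rectangle embedded in $\Sigma$, which meets $\partial \Sigma$ in two opposite sides $I$ and $I'$, and is foliated by arcs from $I$ to $I'$, subject to the following conditions. The sides are intervals of length greater than $1$ in boundary edges, say with labels $g$ and $g'$. The arcs induce an isometry $\tau \colon I \to I'$. Finally, let $\lambda \in \Lambda$ be such that the image of the arc at $t$ lifts to a path from $\gamma_g(t)$ to $\lambda \gamma_{g'}(\tau t)$. Then these two points are at distance at most $\theta$, for all $t \in I$.
\end{definition}

The next lemma says that almost all of the boundary is covered by few bands. The proof uses the standard foliation of thin triangles, in the spirit of Thurston's horocyclic foliation.

\begin{lemma}
\label{bands}
In a diagram with $N \geq 1$ holes, there are at most $15N$ bands with disjoint interiors, whose sides cover $\partial \Sigma$ up to a set of measure at most $200 N \sqrt{R}$.
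\end{lemma}

\begin{proof}
Cut $\Sigma$ into triangles along arcs between the $6N+1$ boundary vertices. An Euler characteristic count shows that there are $8N - 1$ triangles. After a homotopy relative to $\partial \Sigma$, every edge maps to a geodesic loop, and we parametrise the interior edges in the same way as the boundary ones. The boundary of each triangle lifts to a possibly degenerate geodesic triangle in $\HH^n$.

Consider a corner of a triangle, and let $s$ be the Gromov product at that corner. For $0 < t < s$, join the two points at distance $t$ from the corner by an arc. We draw all of these arcs disjointly, as straight segments in a Euclidean model of the triangle. Apart from the vertices, the only points of the three sides that are not endpoints of such arcs are the \emph{internal points}, where the inscribed circle touches the geodesic triangle.

The \emph{width} $\omega(t)$ of an arc is the distance in $\HH^n$ between the lifts of its endpoints. If $\alpha$ is the angle at the corner, then $\sinh(\omega(t)/2) = \sinh(t) \sin(\alpha/2)$. The inscribed circle has diameter at most $\log 3$, so
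\[\omega(t) \leq 2 \frac{\sinh t}{\sinh s} \sinh\Bigl(\frac{\log 3}{2}\Bigr) \leq 2e^{t-s}.\]
Hence the integrals of the widths, over all corners, add up to at most $48N$.

The arcs concatenate to disjoint $1$-manifolds, called \emph{tracks}. Call a point of $\partial \Sigma$ \emph{singular} if it is a vertex, or an internal point, or if its track ends at an internal point. There are at most $6N + 1 + 3(8N-1) \leq 30N$ singular points. Let $J$ be a complementary interval of positive length. The tracks that start in $J$ never meet an internal point, so they all cross the same sequence of edges, and they carry $J$ isometrically to an interval in each of them. If this sequence were infinite, then these intervals would be pairwise disjoint, which is impossible because the edges have finite total length. So the tracks end in $\partial \Sigma$, and by symmetry they define an isometry from $J$ onto another complementary interval. This interval is not $J$, since no track has equal endpoints. We obtain at most $15N$ families of parallel tracks.

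For a non-singular point $x$ in a boundary edge of positive length, lift the image of its track to $\HH^n$, and let $\psi(x)$ be the distance between the endpoints. This is at most the sum of the widths along the track. Every track has two ends, so $\int_{\partial \Sigma} \psi \leq 96N$. Therefore $\{\psi > \theta\}$ has measure at most $96N\sqrt{R}$. On each $J$, the function $\psi$ is the distance between two unit speed geodesics, so it is convex, and $\{\psi \leq \theta\}$ is a subinterval. We restrict each family to a closed interval in this subinterval, losing length at most $1$, and we discard the family if this interval has length at most $1$. These two steps uncover a set of measure at most $60N$, and the remaining families are the required bands.
\end{proof}

\begin{lemma}
\label{reduced}
Suppose that a band in a minimal diagram has both sides on holes, in edges that correspond to the same pair of indices $(i, j)$. Then $\lambda \neq 1$.
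\end{lemma}

\begin{proof}
Suppose that $\lambda = 1$. Then $|t - \tau t| \leq \theta$ on an interval of length greater than $1$, so $\tau$ preserves the direction of $[0, |a_{ij}|]$. On the other hand, $\Sigma$ is oriented, so $\tau$ reverses the orientation of $\partial \Sigma$. It follows that the band joins two distinct holes, with the same index $i$ and opposite signs.

Join their base points by following $c_i$ up to the band, crossing the band, and following $c_i$ backwards. Since $\lambda = 1$, this path maps to a null-homotopic loop. So the contributions of the two holes to the class cancel. Moreover, the boundary curve of a regular neighbourhood of the two holes and the band maps to a loop that represents $r_i r_i^{-1} = 1$. Replacing this neighbourhood by a disc gives a diagram for the same element, with the same class and fewer holes. This contradicts minimality.
\end{proof}

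\subsection{The isoperimetric inequality}

Corollary \ref{few matches} only concerns a bounded number of relators. To pass to arbitrary diagrams we use the following form of the planar separator theorem.

\begin{theorem}[{\cite[Theorem 2]{LT}}]
\label{separator}
For every $\eta > 0$ there exists $k_0$ such that the following holds. From every planar graph with $N$ vertices, one can remove at most $\eta N$ vertices so that each remaining component has at most $k_0$ vertices.
\end{theorem}

We can now prove the main result of this section. The device of ordering relators by multiplicity is taken from Ollivier's proof of the density $1/2$ theorem \cite{ollivier}.

\begin{proposition}
\label{isoperimetric}
With high probability, the following hold whenever $w \in K$ has a minimal expression of size $N \geq 1$.
\begin{enumerate}
    \item $|w| \geq (1-2d)RN$.
    \item There exist $g \in \Lambda$ with $\dist(go, [o, wo]) \leq 7R$, an index $i$ and a sign $s$, such that $g r_i^s g^{-1} w$ has an expression of size $N-1$.
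\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta \coloneqq (1-2d)/12$, let $k_0$ be given by Theorem \ref{separator}, and let $k \coloneqq \lceil 30k_0/\eta \rceil$. We assume the conclusion of Corollary \ref{few matches} for $k$ and $\eta$.

Take a minimal diagram for $w$ with $N$ holes, and the bands from Lemma \ref{bands}. The holes and the bands between them form a planar graph with at most $15N$ edges, possibly with loops and multiple edges. Remove the vertices given by Theorem \ref{separator}, and those of degree greater than $30/\eta$. In total we remove at most $2\eta N$ holes, and each remaining component has at most $k$ vertices and at most $k$ edges.

Consider one such component $\Gamma$, with $N_\Gamma$ holes. Let $i_1, \ldots, i_j$ be the distinct indices of these holes, ordered so that their multiplicities satisfy $m_1 \geq \cdots \geq m_j$. By Lemma \ref{reduced}, each edge of $\Gamma$, read in the appropriate direction, defines a match in the tuple $(a_{i_1 1}, \ldots, a_{i_j 6})$. Let $\nu_l$ and $\mu_l$ be the measures of the new and of the repeated points in the six intervals with index $i_l$, so that $\nu_l + \mu_l \leq 6R$. If the domain of a match has index among $i_1, \ldots, i_l$, then so does its image. Hence Corollary \ref{few matches} gives
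\[\nu_1 + \cdots + \nu_l \geq 6lR(1-d-\eta) \quad \text{for all } l \leq j.\]
Setting $m_{j+1} \coloneqq 0$ and summing by parts:
\[\sum_l m_l \nu_l = \sum_l (m_l - m_{l+1})(\nu_1 + \cdots + \nu_l) \geq 6R(1-d-\eta)N_\Gamma.\]
One side of each band of $\Gamma$ consists of copies of repeated points, and these sides have disjoint interiors. So the bands of $\Gamma$ cover a part of $\partial \Sigma$ of measure at most $2\sum_l m_l \mu_l$. The rest of the boundary of the holes of $\Gamma$ has measure at least
\[\sum_l m_l(\nu_l - \mu_l) \geq \sum_l m_l (2\nu_l - 6R) \geq 6R(1 - 2d - 2\eta)N_\Gamma.\]

Now we sum over all components. Among the points that we have counted, those that lie in no band have measure at most $200N\sqrt{R}$. Those that lie in a band leading to a removed hole have measure at most $6R \cdot 2\eta N$. All others lie in bands leading to the outer boundary, and they have measure at least
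\[6RN\bigl((1-2d-2\eta)(1-2\eta) - 2\eta\bigr) - 200N\sqrt{R} \geq 3(1-2d)RN - 200N\sqrt{R} \geq (1-2d)RN.\]
The outer boundary has length $|w|$, which proves the first item.

In particular, some band joins the outer boundary to a hole. Follow the outer boundary from its base point to this band, cross the band, and follow the hole to its base point. Pushing this path into the interior gives a simple arc, which defines an element $g \in \Lambda$ with $\dist(go, [o, wo]) \leq \theta + 6R$. Cutting along the arc leaves a disc with $N-1$ holes, whose outer boundary represents $g r_i^{s} g^{-1} w$ for some $i$ and $s$. This proves the second item.
\end{proof}

\section{Hyperbolicity and asphericity}
\label{s:aspherical}

Throughout this section we assume the conclusion of Proposition \ref{isoperimetric}; no further randomness is used. For $w \in K$, let $N(w)$ be the least size of an expression for $w$. An expression of this size is minimal, so
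\begin{equation}
\label{eq:area}
|w| \geq (1-2d) R \, N(w).
\end{equation}
In particular $|w| \geq (1-2d)R$ if $w \neq 1$. Because $K$ is normal, it follows that
\begin{equation}
\label{eq:systole}
\dist(x, wx) \geq (1-2d)R - 2\Delta \quad \text{for all } x \in \HH^n \text{ and } 1 \neq w \in K.
\end{equation}

\subsection{Hyperbolicity}

It will be important that the hyperbolicity constant stays bounded as $R$ grows.

\begin{proposition}
\label{hyperbolic}
The Cayley graph $\mathrm{Cay}(G, B)$ is hyperbolic, with a constant that is independent of $R$.
\end{proposition}

\begin{proof}
By \eqref{eq:generate}, the orbit map is a quasi-isometry from $\mathrm{Cay}(\Lambda, B)$ to $\HH^n$ rescaled by $1/R$, with constants independent of $R$. So these Cayley graphs are uniformly hyperbolic. By the stability of local geodesics and quasi-geodesics \cite[III.H.1.7, III.H.1.13, III.H.1.14]{BH}, there is an integer $c$, independent of $R$, with the following property. If a non-empty word $u$ over $B$ labels a $c$-local geodesic in $\mathrm{Cay}(\Lambda, B)$, then it represents an element $w \neq 1$, and every point of $[o, wo]$ lies within $cR$ of $u_1 o$ for some prefix $u_1$ of $u$.

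Take as relators all words of length at most $2c$ that are trivial in $\Lambda$, and the words $a_{i1} \cdots a_{i6}$. Let $u$ be a non-empty word of length $m$ that represents an element $w \in K$. If $u$ is not a $c$-local geodesic, then we shorten it by applying one relator, without changing $w$. Otherwise $w \neq 1$, and we take $g, i, s$ from Proposition \ref{isoperimetric}, applied to an expression of size $N(w)$. By \eqref{eq:generate} we can write $u = u_1 u_2$, so that $g = u_1 v$ in $\Lambda$ for a word $v$ of length at most $2c + 15$. Applying one relator turns $u$ into $u_1 v r_i^s v^{-1} u_2$, which represents $g r_i^s g^{-1} w$. This increases the length by at most $4c + 36$, and decreases $N(w)$.

In both cases the quantity $m + (4c+37)N(w)$ decreases. By \eqref{eq:area} it is initially at most $Cm$. So $G$ has a presentation on $B$ with relators of bounded length, which satisfies a linear isoperimetric inequality with a bounded constant. This implies hyperbolicity, with a constant that only depends on these two bounds \cite[III.H.2.9 and its proof]{BH}.
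\end{proof}

\subsection{Asphericity}

The universal cover $\widetilde X$ is obtained from $K \backslash \HH^n$ by attaching $q$ free $G$-orbits of $2$-cells. The connecting map of this pair is
\[\partial \colon \Z G^q \to H_1(K; \Z), \qquad \bar g \ee_i \mapsto [g r_i g^{-1}].\]

\begin{lemma}
\label{relation module}
The map $\partial$ is injective.
\end{lemma}

\begin{proof}
Let $z \in \ker \partial$, and choose an expression with class $z$. It represents an element $w \in [K, K]$. A commutator of elements of $K$ has an expression with class $0$, hence so does $w^{-1}$. Concatenating, we find an expression for $1$ with class $z$. By Proposition \ref{isoperimetric}, a minimal such expression has size $0$, so $z = 0$.
\end{proof}

It remains to control the higher homology of $K$, which planar diagrams do not see. The idea is to build a chain map out of a Rips complex of $G$, in which each simplex only involves a subgroup of $K$ of bounded rank. Such subgroups are free, so there are no obstructions.

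\begin{proposition}
\label{kernel}
$H_j(K; \Z) = 0$ for all $j \geq 2$.
\end{proposition}

\begin{proof}
We set up four chain complexes. Let $S_*$ be the complex of $K$-coinvariants of the standard resolution $\Z[\Lambda^{*+1}]$. It has a basis of tuples $(g_0, \ldots, g_j)$ modulo left translation by $K$, and it computes $H_*(K; \Z)$. Let $\widehat S_*$ be obtained from $S_*$ by adding the summand $\Z G^q$ in degree $2$, where the boundary of $\bar g \ee_i$ is the $1$-cycle $(g, g r_i)$. By Lemma \ref{relation module}, every $2$-cycle of $\widehat S_*$ lies in $S_2$. So $S_* \to \widehat S_*$ induces isomorphisms in homology in all degrees $j \geq 2$.

Fix $R_0$, depending only on $M$, such that the Rips complex of the orbit $\Lambda o$ at scale $R_0$ is contractible \cite[III.$\Gamma$.3.23]{BH}. Let $Q_* \subset S_*$ be spanned by the tuples with $|g_l^{-1} g_{l'}| \leq R_0$ for all $l, l'$. This inclusion induces isomorphisms in homology.

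Finally, by Proposition \ref{hyperbolic} and the same reference, there is an integer $\rho \geq 1$, independent of $R$, such that the Rips complex of $\mathrm{Cay}(G, B)$ at scale $\rho$ is contractible. Let $P_*$ be its ordered chain complex, which is spanned by the tuples in $G$ of diameter at most $\rho$. By \eqref{eq:systole}, the projection $\Lambda \to G$ maps the basis of $Q_*$ injectively to the basis of $P_*$, so we regard $Q_*$ as a subcomplex of $P_*$ too.

We will extend the inclusion $Q_* \to \widehat S_*$ to a chain map $\varphi \colon P_* \to \widehat S_*$, in degrees at most $n+1$. As $P_*$ is acyclic, this gives $H_j(K; \Z) = 0$ for $2 \leq j \leq n$. The higher groups vanish because $K \backslash \HH^n$ is an aspherical $n$-manifold.

\medskip

Let $E$ be a finite set of basis elements of $S_1$. The pairs that represent them generate a $K$-invariant equivalence relation on $\Lambda$. Let $S_*(E) \subset S_*$ be spanned by the tuples whose entries are all equivalent. Its homology is the direct sum of the groups $H_*(K_Y; \Z)$, where $Y$ runs over representatives of the $K$-orbits of equivalence classes, and $K_Y$ is the stabiliser. The group $K_Y$ acts freely on a connected graph with vertex set $Y$ and at most $|E|$ orbits of edges, so it is generated by $|E|$ elements. By Theorem \ref{free} and \eqref{eq:systole}, if $R$ is large in terms of $|E|$, then $K_Y$ is free, and so
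\begin{equation}
\label{eq:carrier}
H_j(S_*(E)) = 0 \quad \text{for all } j \geq 2.
\end{equation}

By induction on the degree, we define $\varphi(\sigma)$ for each basis element $\sigma$ of $P_*$, together with a set $E_\sigma$, so that:
\begin{itemize}
    \item $E_\sigma$ contains the sets associated with the faces of $\sigma$;
    \item $|E_\sigma|$ is bounded in terms of the degree, independently of $R$;
    \item $\varphi(\sigma) \in S_*(E_\sigma) \oplus \Z G^q$.
\end{itemize}
In degree $0$, let $\varphi$ be the identity and $E_\sigma = \emptyset$. In degree $1$, let $\varphi(\sigma)$ be a lift $(g_0, g_1)$ of $\sigma$ with $|g_0^{-1} g_1| \leq \rho R$, equal to the given lift if $\sigma \in Q_1$, and let $E_\sigma = \{\varphi(\sigma)\}$. In higher degrees, if $\sigma \in Q_*$, then we set $\varphi(\sigma) = \sigma$ and let $E_\sigma$ be the union of the sets of its faces. So assume that $\sigma \notin Q_*$.

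Suppose that $\sigma$ has degree $2$. We can choose representatives so that
\[\varphi(\partial \sigma) = (g_0, g_1) + (g_1, g_2) - (g_0 w, g_2),\]
where $w \in K$ and $|w| \leq 3\rho R$. By \eqref{eq:area} there is an expression $w = \prod_{l=1}^N u_l r_{i_l}^{s_l} u_l^{-1}$ with $N \leq 3\rho/(1-2d)$. Let $y_0 \coloneqq g_0$ and $y_l \coloneqq y_{l-1} u_l r_{i_l}^{s_l} u_l^{-1}$. We let $E_\sigma$ consist of the three pairs above, and of the pairs $(y_{l-1}, y_{l-1} u_l)$ and $(y_{l-1} u_l, y_l u_l)$ for $1 \leq l \leq N$. Note that $(y_{l-1}, y_{l-1} u_l) = (y_l, y_l u_l)$ in $S_1$. Hence all of the elements involved are equivalent, and in $S_*(E_\sigma)$ we have homologies
\[\varphi(\partial \sigma) \sim (y_0, y_N) \sim \sum_l (y_{l-1}, y_l) \sim \sum_l (y_{l-1} u_l, y_{l-1} u_l r_{i_l}^{s_l}).\]
The last cycle is in turn homologous in $S_*(E_\sigma)$ to the boundary of $\sum_l s_l \bar g_0 \bar u_l \ee_{i_l}$. So $\varphi(\partial \sigma)$ is the boundary of an element of $S_2(E_\sigma) \oplus \Z G^q$, which we take as $\varphi(\sigma)$.

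Suppose that $\sigma$ has degree $j$ with $3 \leq j \leq n+1$, and let $E_\sigma$ be the union of the sets of its faces. Then $\varphi(\partial \sigma)$ is a cycle in $\widehat S_{j-1}$, so it has no component in $\Z G^q$, and it lies in $S_{j-1}(E_\sigma)$. The size of $E_\sigma$ is bounded independently of $R$, so by \eqref{eq:carrier} this cycle bounds a chain in $S_j(E_\sigma)$. We take this chain as $\varphi(\sigma)$, which completes the induction.
\end{proof}

\begin{corollary}
\label{aspherical}
The complex $X$ is aspherical.
\end{corollary}

\begin{proof}
By Lemma \ref{relation module}, Proposition \ref{kernel} and the long exact sequence of the pair $(\widetilde X, K \backslash \HH^n)$, we have $H_j(\widetilde X; \Z) = 0$ for $j \geq 2$. Since $\widetilde X$ is simply connected, it is contractible.
\end{proof}

\section{Growth of subgroups}
\label{s:growth}

In this section we assume that $1/3 < d < 1/2$, and we prove the following.

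\begin{theorem}
\label{growth}
Let $\varepsilon > 0$. With high probability, $G$ has property $(T)$, and every subgroup $K < L < \Lambda$ of infinite index in $\Lambda$ satisfies $\delta(L) \leq (2-3d)h + \varepsilon$.
\end{theorem}

For a unitary representation $\pi$ of $G$, consider the self-adjoint operator
\[A_\pi \coloneqq \frac{1}{b} \sum_{a \in B} \pi(\bar a).\]
We will bound its norm in two steps. The first applies to all representations, and the second improves the bound for permutation representations.

\subsection{The link}

Let $W \coloneqq B \times B$, and for $x = (a, a') \in W$ write $\bar x \coloneqq \bar a \bar a' \in G$. Then $A_\pi^2$ is the average over $W$ of the $\pi(\bar x)$, and also of the $\pi(\bar x^{-1})$. Grouping the six letters of $r_i$ into consecutive pairs gives independent uniform elements $x_i, y_i, z_i \in W$, with $\bar x_i \bar y_i \bar z_i = 1$. For $U, V \subset W$ let
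\[e(U, V) \coloneqq \#\{i : x_i \in U, \, y_i \in V\},\]
and let $\mathsf{E}$ be the $W \times W$ matrix with entries $e(\{x\}, \{y\})$. Set
\[D \coloneqq q/|W| \geq \tfrac{1}{2} b^{6d-2} \quad \text{and} \quad \kappa \coloneqq b^{-(3d-1)/2}.\]

\begin{lemma}
\label{link}
With high probability, the following hold.
\begin{enumerate}
    \item Every element of $W$ occurs between $(1-\kappa)D$ and $(1+\kappa)D$ times in each of the sequences $(x_i)$, $(y_i)$ and $(z_i)$.
    \item The matrix $\mathsf{E}$ differs from the constant matrix with entries $q/|W|^2$ by at most $\kappa D$ in operator norm.
    \item For all $U, V \subset W$:
    \[e(U, V) \leq 6q \frac{|U||V|}{|W|^2} + 2(|U| + |V|) \log_2 |W|.\]
\end{enumerate}
\end{lemma}

\begin{proof}
The quantity $\kappa^2 D$ grows like a positive power of $b$. So the first item follows from the Chernoff bounds \cite[Theorems 4.4 and 4.5]{MU} and a union bound.

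The difference in the second item is a sum of $q$ independent centred matrices $Z_i$ of norm at most $2$. Both $\sum \mathbb{E}[Z_i Z_i^*]$ and $\sum \mathbb{E}[Z_i^* Z_i]$ have norm at most $D$. By the matrix Bernstein inequality \cite[Theorem 1.6]{tropp}, the item fails with probability at most $2|W| \exp(-\kappa^2 D/4)$.

For the third item, $e(U, V)$ is binomial with mean $q|U||V|/|W|^2$. If $t$ is at least six times the mean, then $e(U,V) \geq t$ with probability at most $2^{-t}$ \cite[Theorem 4.4]{MU}. Summing over non-empty $U$ and $V$, the item fails with probability at most $\sum_{u, v \geq 1} |W|^{u+v} |W|^{-2(u+v)}$, which tends to $0$.
\end{proof}

From now on we assume the conclusion of Lemma \ref{link}. The next proposition is a quantitative form of \.{Z}uk's criterion \cite{zuk}.

\begin{proposition}
\label{zuk}
If $\pi$ has no non-zero invariant vectors, then $\|A_\pi\|^2 \leq 4\kappa$. In particular $G$ has property $(T)$.
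\end{proposition}

\begin{proof}
Write $P \coloneqq A_\pi^2$, fix a vector $v$, and set $\xi_x \coloneqq \pi(\bar x^{-1})v - Pv$ and $\zeta_y \coloneqq \pi(\bar y)v - Pv$. Both families have mean zero over $W$, and mean square norm $m \coloneqq \langle (1-P^2)v, v \rangle$. The relation $\bar x_i \bar y_i \bar z_i = 1$ gives
\[\|\xi_{x_i} - \zeta_{y_i}\|^2 = \|v - \pi(\bar z_i^{-1})v\|^2.\]
We sum over $i$. By the second item of Lemma \ref{link} we have $|\sum_i \langle \xi_{x_i}, \zeta_{y_i} \rangle| \leq \kappa q m$. By the first item, the left-hand sides then add up to at least $2(1-2\kappa)qm$, and the right-hand sides to at most $2(1+\kappa)q \langle (1-P)v, v \rangle$. Therefore
\[(1-2\kappa)(1-P^2) \leq (1+\kappa)(1-P).\]
So every point $t \neq 1$ in the spectrum of $P$ satisfies $0 \leq t \leq 3\kappa/(1-2\kappa) \leq 4\kappa$. If $1$ were in the spectrum, then it would be isolated, hence an eigenvalue. An eigenvector would be fixed by all $\bar x$ with $x \in W$, and these generate $G$.
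\end{proof}

\subsection{Permutation representations}

The third item of Lemma \ref{link} is much stronger than the second, but it only applies to sets. To use it we need to test the norm on indicator functions. The following dyadic argument is of a well-known type, see \cite{BN, BL}.

\begin{lemma}
\label{dyadic}
Let $\pi$ be the representation on $\ell^2(Y)$, for a $G$-set $Y$. Suppose that $\|A_\pi \one_F\|^2 \leq \beta |F|$ for all finite $F \subset Y$. Then $\|A_\pi\|^2 \leq 16(1 + \log_2 b)\beta$.
\end{lemma}

\begin{proof}
Write $A = A_\pi$. It suffices to consider non-negative finitely supported functions. Rounding their values down to powers of $2$ costs a factor of at most $4$ in the estimate, so let $f = \sum_k 2^k \one_{F_k}$, where the $F_k$ are disjoint.

Fix $p \in Y$ with $Af(p) > 0$, and let $k_0$ be maximal such that $A\one_{F_{k_0}}(p) > 0$. In the sum $Af(p) = \sum_k 2^k A\one_{F_k}(p)$, the term with $k = k_0$ is at least $2^{k_0}/b$. The terms with $2^k \leq 2^{k_0}/b$ add up to at most $2^{k_0}/b$. So at least half of the sum comes from at most $1 + \log_2 b$ terms, and by Cauchy--Schwarz
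\[Af(p)^2 \leq 4(1 + \log_2 b) \sum_k 4^k A\one_{F_k}(p)^2.\]
Summing over $p$ gives $\|Af\|^2 \leq 4(1 + \log_2 b)\beta\|f\|^2$.
\end{proof}

\begin{proposition}
\label{norm}
Let $H < G$ have infinite index, and let $\pi$ be the representation on $\ell^2(G/H)$. Then $\|A_\pi\| \leq 32(1 + \log_2 b)\, b^{1-3d}$.
\end{proposition}

\begin{proof}
Write $A = A_\pi$ and $P = A^2$. Let $F \subset G/H$ be finite and $f = \one_F$. For $p \in G/H$ set
\[U_p \coloneqq \{x \in W : \bar x p \in F\} \quad \text{and} \quad V_p \coloneqq \{y \in W : \bar y^{-1} p \in F\}.\]
Both sets have size $|W| \, Pf(p)$, and $\sum_p Pf(p) = |F|$. By the first and third items of Lemma \ref{link}:
\begin{align*}
\frac{q}{2} \|Af\|^2 = \frac{q}{2} \langle Pf, f \rangle &\leq \sum_i \langle \pi(\bar z_i^{-1})f, f \rangle = \sum_i \langle \pi(\bar y_i)f, \pi(\bar x_i^{-1})f \rangle \\
&= \sum_p e(U_p, V_p) \leq 6q\|Pf\|^2 + 4|W||F|\log_2|W|.
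\end{align*}
So Lemma \ref{dyadic} applies with $\beta = 12\|P\|^2 + 16(\log_2 b)/D$, and gives
\[\|P\| \leq 192(1 + \log_2 b)\|P\|^2 + 256(1 + \log_2 b)^2/D.\]
Since $G/H$ is infinite, $\pi$ has no non-zero invariant vectors, so $\|P\| \leq 4\kappa$ by Proposition \ref{zuk}. As $\kappa \log b \to 0$, the first term on the right is at most $\|P\|/2$. Hence
\[\|A\|^2 = \|P\| \leq 512(1 + \log_2 b)^2/D \leq 1024(1+\log_2 b)^2 \, b^{2-6d}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Property $(T)$ was shown in Proposition \ref{zuk}. Let $H \coloneqq L/K$, let $\pi$ be the representation on $\ell^2(G/H)$, and let $v$ be the indicator function of the trivial coset. The number of $k$-tuples in $B$ whose product lies in $L$ equals $b^k \langle A_\pi^k v, v \rangle$. So by \eqref{eq:generate}, for all $k \geq 1$:
\[\#\{g \in L : |g| \leq k(R - 2\Delta)\} \leq (b\|A_\pi\|)^k.\]
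By Proposition \ref{norm}, it follows that
\[\delta(L) \leq \frac{\log(b\|A_\pi\|)}{R - 2\Delta} \leq \frac{(2-3d)hR + C\log R}{R - 2\Delta}.\]
The right-hand side does not depend on $L$, and tends to $(2-3d)h$ as $R \to \infty$.
\end{proof}

\section{Dimension gaps}

We now put everything together.

\begin{proof}[Proof of Theorem \ref{main quotient}]
Choose $1/3 < d < 1/2$ such that $(2-3d)h \leq h/2 + \varepsilon/2$. For $R$ large enough, there is a choice of relators that satisfies the conclusions of both Proposition \ref{isoperimetric} and Theorem \ref{growth}, the latter with $\varepsilon/2$ in place of $\varepsilon$. Then $X$ is aspherical by Corollary \ref{aspherical}, and $G$ is hyperbolic by Proposition \ref{hyperbolic}. Theorem \ref{growth} gives the other two claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Closed orientable hyperbolic manifolds exist in every dimension \cite{borel}. Let $M$ be one of dimension $n$, let $X$ be given by Theorem \ref{main quotient} with $\varepsilon = 1/4$, and set $G_n \coloneqq \pi_1(X)$. This group is hyperbolic and has property $(T)$. It has a finite $n$-dimensional classifying space, so it is torsion-free. Since $n \geq 3$, we have $H_n(X; \Z) \cong H_n(M; \Z) \cong \Z$.

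Let $H < G_n$ have infinite index, and let $L < \pi_1(M)$ be its preimage. By Theorem \ref{kapovich}:
\[\hd(L) \leq \delta(L) + 1 \leq \frac{n+1}{2} + \frac{1}{4}.\]
The left-hand side is an integer, so $\hd(L) \leq \lceil n/2 \rceil$. As $\lceil n/2 \rceil \geq 2$, Proposition \ref{transfer} gives $\hd(H) \leq \lceil n/2 \rceil$.
\end{proof}

\begin{remark}
\label{limits}
The constant $\frac{n-1}{2}$ in Theorem \ref{main quotient} cannot be lowered, for any choice of infinite proper quotient. Indeed, every non-trivial normal subgroup of $\pi_1(M)$ has critical exponent at least $\frac{n-1}{2}$ \cite{FS}, and this applies to the kernel itself. So $\lceil n/2 \rceil$ is the limit of what Theorem \ref{kapovich} can give. We do not know whether there are hyperbolic groups of arbitrarily large dimension whose infinite-index subgroups have uniformly bounded dimension.
\end{remark}

\end{document}
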